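\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\thr}{\varsigma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The sharp multiplier threshold on solvable extensions]{The sharp multiplier threshold on solvable extensions of stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a homogeneous sub-Laplacian on a stratified group $N$ of homogeneous dimension $Q\ge2$, and let $\Delta=-\partial_u^2+e^{2u}L$ be the associated sub-Laplacian on $G=N\rtimes\RR$. We show that the optimal order of smoothness at infinity in the Mihlin--H\"ormander theorem for $\Delta$ exceeds the optimal order for $L$ by exactly $1/2$. We also show that the latter is less than $Q/2$ on every nonabelian $N$, of any step, so that the known order $(Q+1)/2$ for $\Delta$ is sharp only when $N$ is abelian. For the free $2$-step group on four generators the optimal orders are $6$ on $N$ and $13/2$ on $G$; both are larger than half the topological dimension.
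\end{abstract}

\maketitle

\section{Introduction}

Consider a stratified Lie group $N$, of topological dimension $d$ and homogeneous dimension $Q\ge2$. Choose a basis $X_1,\dots,X_q$ of the first layer of its Lie algebra and set $L=-\sum_jX_j^2$. Letting $u\in\RR$ act on $N$ as the dilation by $e^u$, we obtain a solvable group $G=N\rtimes\RR$ of exponential growth. We equip $G$ with the right Haar measure $\mathrm{d}z\di u$ and with the left-invariant sub-Laplacian
\[
\Delta=-\partial_u^2+e^{2u}L .
\]
This paper determines how smooth a bounded Borel function $F$ on $[0,\infty)$ must be for $F(\Delta)$ to be bounded on all the spaces $L^p(G)$, $1<p<\infty$.

Fix $\psi\in C_c^\infty(\RR)$ with support in $[1/4,4]$ and $\sum_{j\in\ZZ}\psi(2^j\cdot)=1$ on $(0,\infty)$, and put
\[
\|F\|_{0,s}=\sup_{0<t<1}\|F(t\cdot)\psi\|_{H^s},\qquad
\|F\|_{\infty,s}=\sup_{t\ge1}\|F(t\cdot)\psi\|_{H^s},
\]
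where $H^s$ is the $L^2$-Sobolev space. The \emph{sharp threshold} $\thr=\thr(L)$ is the infimum of the $s>1/2$ such that
\begin{equation}\label{eq:MH}
\|F(L)\|_{L^p(N)\to L^p(N)}\le C_{p,s}\,(\|F\|_{0,s}+\|F\|_{\infty,s})
\end{equation}
for all $F$ and all $p\in(1,\infty)$. It satisfies
\[
1\le d/2\le\thr\le Q/2 .
\]
The upper bound is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe}, and the lower bound to Martini, M\"uller and Nicolussi Golo \cite{MMN}. In our main result, $H^1(G)$ and $BMO(G)$ are the Hardy and bounded mean oscillation spaces of \cite[Section 3]{MOV}.

\begin{teo}\label{thm:main}
\textup{(i)} Let $s_0>3/2$ and $s_\infty>\thr(L)+1/2$. Whenever $\|F\|_{0,s_0}$ and $\|F\|_{\infty,s_\infty}$ are finite, $F(\Delta)$ is of weak type $(1,1)$, and it is bounded on $L^p(G)$ for $1<p<\infty$, from $H^1(G)$ to $L^1(G)$, and from $L^\infty(G)$ to $BMO(G)$.

\textup{(ii)} This statement is false if $s_0<3/2$, whatever $s_\infty$ is. It is also false if $s_\infty<\thr(L)+1/2$, whatever $s_0$ is; in this case $L^p$-boundedness already fails for some $p\in(1,\infty)$.
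\end{teo}

We complement this with two results on the value of $\thr(L)$.

\begin{teo}\label{thm:strict}
If $N$ is not abelian, then $\thr(L)<Q/2$. Hence Theorem \ref{thm:main}\textup{(i)} applies with some $s_\infty<(Q+1)/2$.
\end{teo}

\begin{teo}\label{thm:free}
If $N$ is the free $2$-step group on four generators, for which $d=10$ and $Q=16$, then $\thr(L)=6$. Hence the threshold for $s_\infty$ on $G$ is $13/2$.
\end{teo}

Under the stronger assumption $s_\infty>(Q+1)/2$, Theorem \ref{thm:main}(i) was proved by Hebisch and Steger \cite{HS} for abelian $N$ and by Martini, Ottazzi and Vallarino \cite[Theorem 1.1]{MOV} in general. The latter authors asked whether this assumption can be weakened for nonabelian $N$. By Theorem \ref{thm:strict}, it always can.

The closest earlier work is that of Martini and Plewa \cite{MP}. They reached the sharp condition $s_\infty>(d+1)/2$ when $N$ is a direct product of M\'etivier and abelian groups, and the condition $s_\infty>(Q-h+1)/2$ when $N$ is $h$-capacious in the sense of \cite{Ma}. Their method lifts to $G$ a particular kind of weighted Plancherel estimate, and they left open the other groups on which $\thr=d/2$ is known. Theorem \ref{thm:main} lifts any estimate \eqref{eq:MH}, however it was proved. Together with \cite{He,MS,Ma} it recovers the theorems of \cite{MP}. It also gives the sharp condition $s_\infty>(d+1)/2$ for all $2$-step groups with $d\le7$ or with second layer of dimension at most $2$ \cite{MM1}, for the sub-Laplacians on Heisenberg--Reiter groups treated in \cite{Ma2}, and, by the recent preprint of Han and Yang \cite{HY}, for the Engel group.

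Theorem \ref{thm:strict} was proved for $2$-step groups by Martini and M\"uller \cite{MM2}, who raised the question of higher step. The problem of whether $\thr=d/2$ on every stratified group is discussed in \cite{MM1,MP} and is still listed as open, even in step $2$, in \cite{HY}. Theorem \ref{thm:free} answers it in the negative.

We now describe the proofs. In Section \ref{s:threshold} we express $\thr$ through $L^1$-norms of kernels, and we parametrize multipliers of $L$ by radial functions on $\RR^2$.

Section \ref{s:nonabelian} contains the proof of Theorem \ref{thm:strict}. As in \cite{MM1,MM2}, the gain comes from a weight on the second layer. Those papers rely on explicit Laguerre expansions. We use instead the structure of the enveloping algebra to show that multiplication by a second-layer coordinate is, up to a central factor and lower order terms, a derivation of the convolution algebra.

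In Section \ref{s:free} we prove Theorem \ref{thm:free}. The lower bound starts, like the one in \cite{MM2}, from the heat kernel at complex times. The additional growth is produced by central frequencies close to the cone of degenerate skew-symmetric forms.

In Section \ref{s:kernels} we pass to $G$. Hebisch observed that the horizontal sections of the kernel of $F(\Delta)$ are kernels of multipliers of $L$ which do not depend on $N$ (see \cite[Proposition 4.3]{MOV}). In \cite{MOV,MP} this serves to compare weighted $L^2$-norms. We compute these multipliers on $N=\RR^2$, where they are elementary, and obtain an identity for $L^1$-norms. Section \ref{s:theorem} derives both parts of Theorem \ref{thm:main} from this identity; the Calder\'on--Zygmund theory used there is that of \cite{HS,MOV}.

Some questions remain. We do not treat the endpoint $s_\infty=\thr+1/2$, and we do not compute $\thr$ for a general $N$. The gain in Theorem \ref{thm:strict} is small and depends on $N$.

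As for notation, $k_T$ is the convolution kernel of a left-invariant operator $T$, and $k_F$ is short for $k_{F(L)}$. The heat kernels on $G$ and $N$ are $h_t$ and $h^N_t$. The Carnot--Carath\'eodory distance on $G$ is $\varrho$, and $|\cdot|_\varrho$ and $|\cdot|_N$ are the distances from the identity in $G$ and $N$. We set $\hat f(t)=\int f(\lambda)e^{-it\lambda}\di\lambda$, and likewise in several variables. The symbols $\lesssim$ and $\sim$ denote inequality and equivalence up to constant factors.

\section{The sharp threshold on stratified groups}\label{s:threshold}

This section collects the reformulations of \eqref{eq:MH} that are needed later.

\subsection{Reduction to $L^1$-estimates}

Recall that $k_F$ is a Schwartz function if $F$ is \cite{Hu}, that $\|k_{F(t\cdot)}\|_1$ does not depend on $t>0$, and that
\begin{equation}\label{eq:plancherel}
\|k_F\|_2^2=C\int_0^\infty|F(\lambda)|^2\lambda^{Q/2-1}\di\lambda .
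\end{equation}
If $F$ is supported in $[1/8,8]$, then Sikora's comparison with $\RR^Q$ (see \cite[Proposition 4.4]{MOV}) gives
\begin{equation}\label{eq:weighted}
\|(1+|\cdot|_N)^ak_F\|_2\lesssim\|F\|_{H^a},\qquad a=0,1,2,\dots
\end{equation}

Let $\cE_r$ be the space of even functions $f$ such that $\hat f$ is smooth and supported in $[-r,r]$, and write $\|f\|_{(a)}=\|\hat f\|_{H^a}\sim\|(1+|\cdot|)^af\|_2$. For $f\in\cE_r$, finite propagation speed confines the kernels of $f(\sqrt L)$ and $f(\sqrt\Delta)$ to the closed balls of radius $r$ about the identity. Moreover, for $r\ge1$, $\tau>0$ and $a,s\ge0$,
\begin{equation}\label{eq:band}
\|f(\tau\sqrt{\cdot}\,)\psi\|_{H^s}\lesssim r^{s+1}(1+\tau)^{s-1/2-a}\|f\|_{(a)} .
\end{equation}
For integer $s$ this follows from $\|f^{(j)}\|_{(a)}\lesssim r^j\|f\|_{(a)}$ if $\tau\ge1$, and from $\|f^{(j)}\|_\infty\lesssim r^{j+1/2}\|f\|_2$ if $\tau\le1$. The other values of $s$ are obtained by interpolation.

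If $F\in H^s$ is supported in $[1/4,4]$, a dyadic partition of unity on the Fourier side (cf.\ \cite[Lemma 5.2]{MOV}) yields
\begin{equation}\label{eq:decomp}
F(\lambda^2)=\sum_{\ell\ge0}f_\ell(\lambda),\qquad f_\ell\in\cE_{2^\ell},\qquad \|f_\ell\|_{(a)}\le C_a2^{-\ell s}\|F\|_{H^s}\quad\forall a\ge0 .
\end{equation}
Fix $\phi\in C_c^\infty(1/8,8)$ equal to $1$ on $[1/4,4]$, and $\tilde\phi\in C_c^\infty(1/16,16)$ equal to $1$ on $[1/8,8]$. For $R\ge1$ let
\[
\cB_R=\{\phi\, f(\sqrt\cdot\,): f\in\cE_R,\ \|f\|_2\le1\}.
\]
Then $\|F\|_{H^a}\le C_aR^a$ for all $F\in\cB_R$ and $a\ge0$.

\begin{lem}\label{lem:threshold}
The number $\thr$ is the infimum of the $s>1/2$ such that
\begin{equation}\label{eq:L1}
\|k_F\|_1\lesssim\|F\|_{H^s}\qquad\text{for all smooth $F$ supported in $[1/4,4]$.}
\end{equation}
Furthermore, $\thr\le\sigma$ if $\sigma\ge1/2$ and one of the following holds for all $R\ge1$:
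\begin{enumerate}
\item[(a)] $\|k_F\|_1\lesssim R^\sigma$ for all $F\in\cB_R$;
\item[(b)] $\|k_{f(\sqrt L)}\|_1\lesssim R^\sigma\|f\|_{(a)}$ for all $f\in\cE_R$ and some fixed $a$.
\end{enumerate}
Finally, if $s>\thr$ and $F$ is a Schwartz function, then
\begin{equation}\label{eq:global}
\|k_F\|_1\lesssim\|F\|_{H^s(0,4)}+\sum_{j\ge0}\|F(2^j\cdot)\psi\|_{H^s}.
\end{equation}
\end{lem}
\begin{proof}
It is a standard consequence of Calder\'on--Zygmund theory that \eqref{eq:L1} implies \eqref{eq:MH} for every larger $s$; see \cite[Theorem 4.6]{Ma}. By \eqref{eq:decomp}, each of (a) and (b) implies \eqref{eq:L1} for all $s>\sigma$.

Conversely, assume \eqref{eq:MH} and let $F\in\cB_R$. Since $k_F=F(L)k_{\tilde\phi}$, we have $\|k_F\|_p\lesssim R^s$. Use H\"older's inequality on $\{|z|_N\le R^2\}$, and \eqref{eq:weighted} with $a=Q$ on the complement. This gives $\|k_F\|_1\lesssim R^{s+2Q/p'}+1$, where $p'=p/(p-1)$. Thus (a) holds for all $\sigma>s$, and the first two assertions follow.

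In \eqref{eq:global} we may assume $F(0)=0$, after subtracting $F(0)e^{-\lambda}$. As $s>1$, we then have $\|F(2^j\cdot)\psi\|_{H^s}\lesssim2^{j/2}\|F\|_{H^s(0,4)}$ for $j<0$. It remains to apply \eqref{eq:L1} to each $F(2^j\cdot)\psi$ and sum.
\end{proof}

\subsection{Radial functions on the plane}

Given a radial Schwartz function $\Phi$ on $\RR^2$, write $\hat\Phi(\xi)=F(|\xi|^2)$ and define
\[
\cT\Phi=k_{F(L)},\qquad [\Phi]=\|\cT\Phi\|_{L^1(N)} .
\]
Because $L$ is homogeneous, this norm scales like that of $L^1(\RR^2)$:
\begin{equation}\label{eq:scaling}
[\Phi]=\rho^2\,[\Phi(\rho\,\cdot)]\qquad\forall\rho>0 .
\end{equation}

\begin{lem}\label{lem:plane}
Let $\sigma>\thr-1$ and $\rho\ge1$.
\begin{enumerate}
\item[(i)] If $\Phi$ is smooth, radial and supported in $\{|v|\le\rho\}$, then $[\Phi]\lesssim\|\Phi\|_{H^\sigma(\RR^2)}$.
\item[(ii)] If $\gamma$ is smooth and supported in $[-\rho,\rho]$, then $[\gamma(c+|\cdot|^2)]\lesssim\|\gamma\|_{H^\sigma(\RR)}$, uniformly in $c\ge0$.
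\end{enumerate}
\end{lem}
\begin{proof}
Note that $\sigma>0$. The function $f(\lambda)=\hat\Phi(\lambda,0)$ belongs to $\cE_\rho$. Polar coordinates, together with $\|f\|_\infty\le\|\Phi\|_1$, give $\|f\|_{(\sigma+1/2)}\lesssim\|\Phi\|_{H^\sigma}$. Each derivative of $F(\lambda)=\int\Phi(v)\cos(v_1\sqrt\lambda)\di v$ is $O(\|\Phi\|_1)$ on $[0,4]$. So (i) follows from \eqref{eq:global} and \eqref{eq:band}, with $\thr<s<\sigma+1$ and $a=\sigma+1/2$.

For (ii), observe that $\int_{\RR^2}|\gamma(c+|v|^2)|^2\di v\le\pi\|\gamma\|_2^2$. By the chain rule, for a fixed $\chi\in C_c^\infty(\RR)$ the map $\gamma\mapsto(\chi\gamma)(c+|\cdot|^2)$ is bounded from $H^j(\RR)$ to $H^j(\RR^2)$ for each integer $j\ge0$, uniformly in $c\ge0$. Now interpolate and apply (i).
\end{proof}

\section{Nonabelian stratified groups}\label{s:nonabelian}

Here $N$ is nonabelian, and our aim is Theorem \ref{thm:strict}. In exponential coordinates, let $x_1,\dots,x_q$ be the coordinates of the first layer and let $y$ be one coordinate of the second layer. For $F\in\cB_R$, \eqref{eq:weighted} gives $\|yk_F\|_2\lesssim R^2$. We shall lower this exponent.

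\subsection{Derivations of the convolution algebra}

The distributions supported at the identity form a convolution algebra $\cU$, isomorphic to the complex enveloping algebra and graded by the dilations. Let $\cZ$ be its centre and $\mathbb K$ the field of fractions of $\cZ$. We use two classical facts:
\begin{itemize}
\item since $N$ is nilpotent, $\cU\otimes_\cZ\mathbb K$ is a Weyl algebra over $\mathbb K$ (see \cite{NG} and \cite[\S4.7]{Di});
\item every $\mathbb K$-linear derivation of a Weyl algebra over $\mathbb K$ is inner \cite[\S4.6]{Di}.
\end{itemize}
Let $\cA$ be the convolution algebra $\cU+\mathcal S(N)$; the elements of $\cZ$ are central in $\cA$. By the Baker--Campbell--Hausdorff formula, multiplication by $x_i$ is a derivation of $\cA$, and there is a skew-symmetric real matrix $(\omega_{ij})$ such that
\begin{equation}\label{eq:leibniz}
y(f*g)=(yf)*g+f*(yg)+\sum_{i,j}\omega_{ij}\,(x_if)*(x_jg)\qquad\forall f,g\in\cA .
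\end{equation}

\begin{prop}\label{prp:derivation}
There exist a nonzero $c\in\cZ$, homogeneous of some degree $m\ge1$, and $u_1,\dots,u_q\in\cU$ such that
\[
Df=c*(yf)-\sum_j\big(u_j*(x_jf)+(x_jf)*u_j\big)
\]
defines a derivation of $\cA$.
\end{prop}
\begin{proof}
Derivations preserve the centre, so $xf=(x_1f,\dots,x_qf)$ lies in $\mathbb K^q$ for all $f\in\cZ$. Let $V$ be the $\mathbb K$-span of these vectors, and regard $\omega$ as a bilinear form on $\mathbb K^q$. If $f,g\in\cZ$, comparing \eqref{eq:leibniz} for $f*g$ and for $g*f$ gives $\omega(xf,xg)=\omega(xg,xf)$. Hence $\omega$ vanishes on $V\times V$.

Choose a $\mathbb K$-linear projection $P$ onto $V$, and let $(c_{ij})$ be the matrix of the form $(v,w)\mapsto\frac12\omega(v-Pv,w+Pw)$. Then $c_{ij}-c_{ji}=\omega_{ij}$, and $\sum_ic_{ij}v_i=0$ for all $v\in V$. The second property says that the derivation $f\mapsto\sum_ic_{ij}*(x_if)$ of $\cU\otimes_\cZ\mathbb K$ annihilates $\cZ$. It is therefore $\mathbb K$-linear, hence inner. After clearing denominators we obtain $c,c_{ij}\in\cZ$, with $c\ne0$, and $u_j\in\cU$ such that
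\begin{equation}\label{eq:inner}
c_{ij}-c_{ji}=\omega_{ij}\,c,\qquad [u_j,f]=\sum_ic_{ij}*(x_if)\quad\forall f\in\cU,
\end{equation}
where $[u,f]=u*f-f*u$. Multiplying by an element of the last layer, we may assume that $c$ has a nonzero component of some degree $m\ge1$. We keep only the components of degree $m$ of $c$ and $c_{ij}$, and of degree $m-1$ of $u_j$; this preserves \eqref{eq:inner}.

A differential operator with polynomial coefficients that annihilates $\cU$ is zero, because its transpose maps every polynomial to a polynomial vanishing to infinite order at the origin. So \eqref{eq:inner} holds for all $f\in\cA$. If $Sf$ denotes the sum in the definition of $Df$, then
\[\begin{split}
S(f*g)-(Sf)*g-f*(Sg)&=\sum_j\big([u_j,f]*(x_jg)-(x_jf)*[u_j,g]\big)\\
&=\sum_{i,j}(c_{ij}-c_{ji})*(x_if)*(x_jg).
\end{split}\]
This is the last term of \eqref{eq:leibniz} convolved with $c$, so $D$ is a derivation.
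\end{proof}

A derivation costs only one derivative of the multiplier. The proof uses the Daletskii--Krein formula of divided differences, which also plays a role in \cite{HY}.

\begin{lem}\label{lem:onederivative}
Let $D$ be a differential operator with polynomial coefficients that is a derivation of $\cA$, and let $u,v\in\cU$. Then $\|u*(Dk_F)*v\|_2\lesssim\|F\|_{H^1}$ for all smooth $F$ supported in $[1/8,8]$.
\end{lem}
\begin{proof}
Put $\kappa=k_{\tilde\phi}$ and $I=[1/16,16]$. Since $k_F=\kappa*k_F*\kappa$, the Leibniz rule, Young's inequality and \eqref{eq:plancherel} reduce the problem to estimating $\|Dk_F\|_2$.

Write $Lf=f*\Lambda$ with $\Lambda\in\cU$, and let $L'f=\Lambda*f$ be the right-invariant sub-Laplacian. It commutes strongly with $L$, and $H(L')f=k_H*f$. For a polynomial $P$ we have $k_{\tilde\phi^2P}=\kappa*P(\Lambda)*\kappa$. The Leibniz rule gives
\[
Dk_{\tilde\phi^2P}=(D\kappa)*k_{\tilde\phi P}+k_{\tilde\phi P}*(D\kappa)+P^{[1]}(L',L)g,
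\]
where $g=\kappa*(D\Lambda)*\kappa$ and $P^{[1]}(a,b)=(P(a)-P(b))/(a-b)$. The first two terms have $L^2$-norm $O(\|P\|_{L^2(I)})$. The joint spectral measure of $g$ is supported in $I\times I$. On this set $|P^{[1]}(a,b)|\le H(a)$, where $H$ is the uncentred Hardy--Littlewood maximal function of $P'\mathbf 1_I$. Consequently
\[
\|P^{[1]}(L',L)g\|_2\le\|H(L')g\|_2\le\|k_{H\tilde\phi}\|_2\,\|(D\Lambda)*\kappa\|_1\lesssim\|P'\|_{L^2(I)} .
\]
Now let $P\to F$ in $H^1(I)$. Then $k_{\tilde\phi^2P}\to k_F$ in $L^2$, so $Dk_{\tilde\phi^2P}\to Dk_F$ as distributions, and the bound passes to the limit.
\end{proof}

\subsection{Weighted $L^2$-estimates}

To remove the factor $c$ we use the orbit method \cite[Chapter 4]{CG}. There is a nonzero polynomial $p$ on the dual $\mathfrak n^*$ of the Lie algebra, of degree at most $m$ and constant on coadjoint orbits, such that $c$ acts in each irreducible unitary representation $\pi$ as the value $p(\pi)$ of $p$ on the corresponding orbit. Let $\Pi_\delta$ be the orthogonal projection on $L^2(N)$ which multiplies the group Fourier transform by the indicator function of $\{|p(\pi)|\le\delta\}$. Then
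\begin{equation}\label{eq:chebyshev}
\|g-\Pi_\delta g\|_2\le\delta^{-1}\|c*g\|_2\qquad\forall g\in\mathcal S(N).
\end{equation}

\begin{lem}\label{lem:sublevel}
If $F$ is supported in $[1/8,8]$, then $\|\Pi_\delta k_F\|_2\lesssim\delta^{1/(2m)}\|F\|_2$ for all $\delta>0$.
\end{lem}
\begin{proof}
Let $\mathrm d\pi$ be the Plancherel measure. For Borel sets $B\subset(0,\infty)$ define
\[
\nu_\delta(B)=\int\tr\mathbf 1_{\{\lambda\in B\,:\,|p(\pi)|\le\delta\lambda^{m/2}\}}(\pi(L))\di\pi .
\]
Since $c$ and $L$ are homogeneous of degrees $m$ and $2$, we have $\nu_\delta((0,t])=t^{Q/2}\nu_\delta((0,1])$. Let $\hat h$ be the Euclidean Fourier transform of $h_1^N\circ\exp$, a Schwartz function on $\mathfrak n^*$. By Kirillov's character and Plancherel formulas,
\[
\nu_\delta((0,1])\le e\int_{|p(\pi)|\le\delta}\tr\pi(h_1^N)\di\pi=C\int_{|p(\xi)|\le\delta}\hat h(\xi)\di\xi\lesssim\delta^{1/m}.
\]
The last step is trivial for $\delta\ge1$. For $\delta\le1$, integrate first along a direction in which the top-degree part of $p$ does not vanish: each such line meets $\{|p|\le\delta\}$ in a set of length $O(\delta^{1/m})$. To conclude, note that $\|\Pi_\delta k_F\|_2^2\le\int|F|^2\di\nu_{\delta'}$, where $\delta'=8^{m/2}\delta$.
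\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strict}]
Let $F\in\cB_R$ and $k=k_F$. For $u\in\cU$ we have $u*k=(u*k_{\tilde\phi})*k$, so \eqref{eq:weighted} and Young's inequality give $\|(1+|\cdot|_N)^a(u*k)\|_2\lesssim R^a$. Hence, by the product rule for differentiation,
\begin{equation}\label{eq:crude}
\|P_1\,(u*(P_2k))\|_2\lesssim R^{a_1+a_2}
\end{equation}
for all polynomials $P_1,P_2$ of homogeneous degrees $a_1,a_2$.

Set $g=c*(yk)$. Lemma \ref{lem:onederivative}, applied to the derivation of Proposition \ref{prp:derivation} and to the $x_j$, shows that $\|g\|_2\lesssim R$. By \eqref{eq:crude}, $\|y^2g\|_2\lesssim R^6$, so $\|yg\|_2\lesssim R^{7/2}$ by the Cauchy--Schwarz inequality. Moreover \eqref{eq:leibniz} gives
\[
c*(y^2k)=yg-(yc)*(yk)-\sum_{i,j}\omega_{ij}\,(x_ic)*(x_jyk),
\]
and therefore $\|c*(y^2k)\|_2\lesssim R^{7/2}$. From \eqref{eq:chebyshev} and Lemma \ref{lem:sublevel} we get
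\[
\|yk\|_2^2=\langle(1-\Pi_\delta)(y^2k),k\rangle+\langle y^2k,\Pi_\delta k\rangle\lesssim\delta^{-1}R^{7/2}+\delta^{1/(2m)}R^4 .
\]
The choice $\delta=R^{-1/4}$ yields $\|yk\|_2\lesssim R^{2-\theta}$, with $\theta=1/(16m)$.

Thus $\|Wk\|_2\lesssim1$ for the weight $W=(1+|z|_N/R)^Q+R^{\theta-2}|y|$. On the other hand, by rescaling,
\[
\int_NW^{-2}\le R^{Q-\theta/2}\int_N(1+|z|_N)^{-3Q/2}|y|^{-1/2}\di z\lesssim R^{Q-\theta/2}.
\]
So $\|k\|_1\lesssim R^{Q/2-\theta/4}$, and Lemma \ref{lem:threshold}(a) gives $\thr\le Q/2-1/(64m)$.
\end{proof}

\section{The free $2$-step group on four generators}\label{s:free}

In this section $N=\RR^4\times\Lambda^2\RR^4$, with product $(x,y)(\tilde x,\tilde y)=(x+\tilde x,y+\tilde y+\frac12x\wedge\tilde x)$. Up to an automorphism, $L$ corresponds to the standard basis of $\RR^4$. Theorem \ref{thm:free} is the conjunction of Propositions \ref{prp:lower} and \ref{prp:upper} below.

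We work with the partial Fourier transform $K(x,\mu)=\int k(x,y)e^{-i\mu\cdot y}\di y$ of a kernel $k$. For $\mu=(\mu_{ij})_{i<j}\in\RR^6$, define the skew-symmetric matrix $J_\mu$ by $\langle J_\mu x,\tilde x\rangle=\mu\cdot(x\wedge\tilde x)$, and let $\pm ib_1,\pm ib_2$ be its eigenvalues, with $b_1\ge b_2\ge0$. Given $x\ne0$, choose an orthonormal basis in which $x=|x|e_4$, and split $\mu$ into
\[
\mu'=(\mu_{23},-\mu_{13},\mu_{12}),\qquad \nu=(\mu_{14},\mu_{24},\mu_{34}).
\]
Let $y=(y',y'')$ be the dual splitting. Then $|x\wedge y|=|x||y'|$ and
\begin{equation}\label{eq:eigen}
b_1^2+b_2^2=|\mu'|^2+|\nu|^2,\qquad b_1b_2=|\mu'\cdot\nu|,\qquad |J_\mu x|=|x||\nu| .
\end{equation}

\subsection{The lower bound}

Suppose that $b_1>b_2>0$, and let $x^{(j)}$ be the projection of $x$ on the eigenspace of $-J_\mu^2$ with eigenvalue $b_j^2$. For $\operatorname{Re}\tau>0$, Mehler's formula (see \cite[Section 2]{MM2}) says that the partial Fourier transform of $h^N_\tau$ is
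\begin{equation}\label{eq:mehler}
\prod_{j=1}^2\frac{b_j}{4\pi\sinh(\tau b_j)}\exp\Big(-\frac{b_j}4\coth(\tau b_j)\,|x^{(j)}|^2\Big).
\end{equation}

\begin{prop}\label{prp:lower}
$\thr\ge6$.
\end{prop}
\begin{proof}
Let $R$ be large, let $t$ range over the integers in $[R,2R]$, and fix $x$ with $R\le|x|\le2R$. Denote by $K_t$ the function \eqref{eq:mehler} with $\tau=1+it$. We evaluate it at
\begin{equation}\label{eq:points}
\mu'=b\theta,\qquad\nu=(\beta\theta+\zeta)/t,
\end{equation}
where $\theta\in S^2$, $\zeta\in\theta^\perp$, the numbers $b-B$, $\beta$, $|\zeta|$ lie in $[1,2]$, and $B$ is a large constant. By \eqref{eq:eigen},
\[
b_1=b+O_B(R^{-2}),\qquad b_2=\beta/t+O_B(R^{-3}),\qquad b_1|x^{(1)}|\le|J_\mu x|\le6 .
\]
So the first factor in \eqref{eq:mehler} equals
\[
\frac b{2\pi}\,e^{-b-itb}\,\big(1+O(B^{-1})+O_B(R^{-1})\big).
\]
Moreover $|x^{(2)}|^2=|x|^2+O(1)$ and $\coth(\tau b_2)=-i\cot\beta+\beta/(t\sin^2\beta)+O_B(R^{-2})$. With $T(\beta)=\frac14\beta\cot\beta$, the second factor therefore equals
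\[
\frac{\beta}{4\pi it\sin\beta}\exp\Big(i\frac{|x|^2}tT(\beta)-\frac{|x|^2\beta^2}{4t^2\sin^2\beta}\Big)\big(1+O_B(R^{-1})\big).
\]
Take a nonzero smooth $\chi\ge0$ supported in $[1,2]$ and define, with $\mu$ as in \eqref{eq:points},
\[
\ell_t(K)=i\int_{S^2}\int_\RR\int_\RR\int_{\theta^\perp}K(x,\mu)\,e^{itb-i|x|^2T(\beta)/t}\,\chi(b-B)\chi(\beta)\chi(|\zeta|)\di\zeta\di\beta\di b\di\theta .
\]
Once $B$ is fixed large enough, the above expansions show that, for all large $R$,
\begin{equation}\label{eq:diagonal}
\operatorname{Re}\ell_t(K_t)\gtrsim R^{-1}.
\end{equation}

Next write $\ell_t(K)=\int k(x,y)\,\Gamma_t(y)\di y$. The integrals in $b$, $\zeta$ and $\beta$ that define $\Gamma_t$ separate, and the first two are Fourier transforms of test functions. Hence
\[
|\Gamma_t(y)|\lesssim\int_{S^2}(1+|t-\theta\cdot y'|)^{-2}\,(1+|\theta\times y''|/R)^{-3}\,|I_t(\theta\cdot y'')|\di\theta,
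\]
where $I_t(a)=\int\chi(\beta)e^{-i(|x|^2T(\beta)+a\beta)/t}\di\beta$. Both $T'$ and $T''$ are negative on $[1,2]$, since all the nonconstant terms of the Maclaurin series of $T$ are. So $|I_t(a)|\lesssim R^{-1/2}$ for all $a$, by van der Corput's lemma. Also $|I_t(a)|\lesssim R^{-3}$ if $|a|\le c_0R^2$ and $c_0>0$ is small, by integration by parts. When $|y''|>c_0R^2$, the integral of $(1+|\theta\times y''|/R)^{-3}$ over $S^2$ is $O(R^{-2})$. As the first factor has bounded sum in $t$, we obtain in both cases
\begin{equation}\label{eq:dual}
\sum_t|\Gamma_t(y)|\lesssim R^{-5/2}\qquad\forall y .
\end{equation}

Let $\epsilon_t$ be independent random signs, let $F(\lambda)=\sum_t\epsilon_te^{-(1+it)\lambda}$, and let $K=\sum_t\epsilon_tK_t$ be the partial Fourier transform of $k_F$. By \eqref{eq:diagonal} and \eqref{eq:dual},
\[
1\lesssim\operatorname{Re}\sum_t\ell_t(K_t)=\mathbb E\operatorname{Re}\sum_t\epsilon_t\ell_t(K)\lesssim R^{-5/2}\,\mathbb E\int|k_F(x,y)|\di y .
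\]
Integration over $R\le|x|\le2R$ gives $\mathbb E\|k_F\|_1\gtrsim R^{13/2}$. By Parseval's identity, the $j$th derivative of $\sum_t\epsilon_te^{-it\lambda}$ has $L^2$-norm $O(R^{j+1/2})$ on each period. So \eqref{eq:global} gives $\|k_F\|_1\lesssim R^{s+1/2}$ for all $s>\thr$ and all choices of signs. It follows that $s\ge6$.
\end{proof}

\subsection{The upper bound}

Fix $\alpha\in(0,1)$ and put $w_n(\mu)=|\mu|^{-n}b_2^{-\alpha}$ for $n\in\{0,4\}$. We first check that
\begin{equation}\label{eq:A1}
\mathcal Mw_n\lesssim w_n,
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator on $\RR^6$. By \eqref{eq:eigen}, $2b_2=\big||\mu'+\nu|-|\mu'-\nu|\big|$. Thus $b_2$ is Lipschitz, and $\{b_2<\delta\}$ meets any ball of radius $\rho$ in a set of measure $O(\delta\rho^5)$. So the mean of $b_2^{-\alpha}$ on $B(\mu,\rho)$ is $O(\max\{\rho,b_2(\mu)\}^{-\alpha})$, which settles the radii $\rho\le|\mu|/2$. For larger radii, use that $w_n$ is homogeneous of degree $-n-\alpha>-6$: its mean on $B(0,3\rho)$ is $C\rho^{-n-\alpha}\lesssim w_n(\mu)$.

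Let $E=\mu\cdot\nabla_\mu$ and
\[
\|K\|_*^2=\int_{\RR^4}\int_{\RR^6}|K(x,\mu)|^2\,(1+|J_\mu x|^2)^3\,(w_0+w_4)(\mu)\di\mu\di x .
\]
For an even Schwartz function $f$, let $K^f$ be the partial Fourier transform of $k_{f(\sqrt L)}$.

\begin{lem}\label{lem:star}
There is $a\ge0$ such that $\|\nabla_\mu^iE^jK^f\|_*\lesssim R^{2i+j}\|f\|_{(a)}$ for all $R\ge1$, $f\in\cE_R$ and $i+j\le2$.
\end{lem}
\begin{proof}
Multiplication by a function of $\mu$ commutes with left and right translations. By the spectral theorem, $\iint|K^f|^2w_n$ is then the integral of $|f|^2$ against a measure on $(0,\infty)$. Since
\begin{equation}\label{eq:dilation}
K^{f(\tau\cdot)}(x,\mu)=\tau^{-4}K^f(x/\tau,\tau^2\mu),
\end{equation}
this measure is $C\lambda^{15-2n-2\alpha}\di\lambda$. The constant is finite, because $w_n$ is locally integrable and $h_1^N$ is a Schwartz function.

Every left-invariant differential operator is dominated in $L^2$ by a power of $1+L$ \cite{Fo}. Likewise, every right-invariant one is dominated by a power of $1+L'$, where $L'$ is the right-invariant sub-Laplacian, and $L$ and $L'$ agree on kernels of multipliers. Multiplication by a component of $iJ_\mu x$ corresponds to the difference of a left-invariant and a right-invariant vector field. Hence, for each left-invariant differential operator $X$, acting on the Fourier side, there is $a$ such that
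\begin{equation}\label{eq:starbasic}
\|XK^f\|_*\lesssim\|f\|_{(a)} .
\end{equation}

Differentiation of \eqref{eq:dilation} gives $2EK^f=K^{\lambda f'}+(4+x\cdot\nabla_x)K^f$, and $x\cdot\nabla_x=\sum_lx_lX_l$. For $f\in\cE_R$ we have $|x|\le R$ on the support of $K^f$, while $\lambda f'\in\cE_R$ and $\|\lambda f'\|_{(a)}\lesssim R\|f\|_{(a+1)}$. So \eqref{eq:starbasic} proves the lemma for $i=0$.

Finally, $H=E^jK^f$ is the partial Fourier transform of a function supported where $|y|\lesssim R^2$. Each $\mu$-derivative of $H$ of order $i$ is therefore $R^{2i}$ times the convolution in $\mu$ of $H$ with $R^{12}\varphi(R^2\cdot)$, for a fixed Schwartz function $\varphi$. For $|x|\le R$ we have $1+|J_\mu x|\le(1+|J_{\tilde\mu}x|)(1+R^2|\mu-\tilde\mu|)$. The Cauchy--Schwarz inequality and \eqref{eq:A1} now give $\|\nabla_\mu^iH\|_*\lesssim R^{2i}\|H\|_*$.
\end{proof}

\begin{prop}\label{prp:upper}
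$\thr\le6$.
\end{prop}
\begin{proof}
Let $f\in\cE_R$ with $\|f\|_{(a)}\le1$, and write $k=k_{f(\sqrt L)}$ and $K=K^f$. Fix $x\ne0$. The Euclidean Laplacian $\Delta_{\mu'}$ in the variable $\mu'$ satisfies
\[
|\mu'|^2\Delta_{\mu'}=E'(E'+1)+(\mu'\times\nabla_{\mu'})^2,\qquad E'=\mu'\cdot\nabla_{\mu'}=E-\nu\cdot\nabla_\nu .
\]
Since $k$ is $SO(4)$-invariant, $K$ is invariant under simultaneous rotations of $\mu'$ and $\nu$. Thus $(\mu'\times\nabla_{\mu'})^2K=(\nu\times\nabla_\nu)^2K$. Adding the trivial bound for $|\nu|^2|\Delta_{\mu'}K|$, we find
\[
|\mu|^2|\Delta_{\mu'}K|\lesssim\sum_{i+j\le2}|\nu|^i\,|\nabla_\mu^iE^jK| .
\]
By \eqref{eq:eigen}, $|x|^2|\nu|^i\le R^{2-i}|J_\mu x|^i$ for $|x|\le R$. Moreover $|x|^\alpha\le b_2^{-\alpha}|J_\mu x|^\alpha$. Set $W=|x|^\alpha(1+R^{-8}|x\wedge y|^4)$. Plancherel's theorem in $y$ and Lemma \ref{lem:star} yield
\[\begin{split}
\int_NW|k|^2&\sim\iint|x|^\alpha\big(|K|^2+R^{-8}|x|^4|\Delta_{\mu'}K|^2\big)\\
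&\lesssim\|K\|_*^2+R^{-8}\sum_{i+j\le2}R^{4-2i}\|\nabla_\mu^iE^jK\|_*^2\lesssim1 .
\end{split}\]
On the support of $k$ we have $|x|\le R$ and $|y''|\lesssim R^2$. Integrating first in $y'\in\RR^3$, we see that the integral of $W^{-1}$ over this set is at most a multiple of
\[
R^6\int_{|x|\le R}|x|^{-\alpha}(R^2/|x|)^3\di x\sim R^{13-\alpha}.
\]
So $\|k\|_1\lesssim R^{(13-\alpha)/2}$. Apply Lemma \ref{lem:threshold}(b) and let $\alpha\to1$.
\end{proof}

\section{The sub-Laplacian $\Delta$ and its convolution kernels}\label{s:kernels}

From now on $N$ is again arbitrary. We compute the $L^1(G)$-norm of the kernel of $f(\sqrt\Delta)$ in terms of the norm $[\,\cdot\,]$, and then we estimate it.

\subsection{A formula for the $L^1$-norm}

For $f\in\cE_r$, define $g_f$ on $[2,\infty)$ by
\[
g_f(2\cosh t)=-\frac{\hat f'(t)}{4\pi^2\sinh t}.
\]
The right-hand side is smooth and even, so $g_f$ is smooth. It also has compact support.

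\begin{prop}\label{prp:identity}
For all $r>0$ and $f\in\cE_r$,
\begin{equation}\label{eq:identity}
\|k_{f(\sqrt\Delta)}\|_{L^1(G)}=\int_\RR\big[g_f(2\cosh u+|\cdot|^2)\big]\di u .
\end{equation}
\end{prop}
\begin{proof}
Let $\tilde\Delta$ be the operator corresponding to $N=\RR^2$. The group $\RR^2\rtimes\RR$ is the real hyperbolic $3$-space, and $2\cosh|(v,u)|_\varrho=2\cosh u+e^{-u}|v|^2$ there. The spherical inversion formula in this dimension (see \cite{CGHM,MT}) reads
\begin{equation}\label{eq:H3}
k_{f(\sqrt{\tilde\Delta})}(v,u)=e^{-u}g_f(2\cosh u+e^{-u}|v|^2).
\end{equation}

Let $\mathcal J$ be the span of the functions $e^{-t\lambda}$, $t>0$. By \cite[Proposition 4.3]{MOV}, for $F\in\mathcal J$ one has $k_{F(\Delta)}(\cdot,u)=k_{M_{F,u}(L)}$, with a function $M_{F,u}$ that does not depend on $N$. Taking $N=\RR^2$, we see that $M_{F,u}(|\xi|^2)$ is the Fourier transform of $k_{F(\tilde\Delta)}(\cdot,u)$. We use this as the definition of $M_{F,u}$ for $F=f(\sqrt\cdot\,)$.

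The Plancherel measures of $\Delta$ and $\tilde\Delta$ have polynomial growth \cite[Corollary 4.6]{MOV}. Hence there are $F_n\in\mathcal J$ such that $k_{F_n(\Delta)}\to k_{F(\Delta)}$ and $k_{F_n(\tilde\Delta)}\to k_{F(\tilde\Delta)}$ in $L^2$. Along a subsequence, the sections at height $u$ converge in $L^2$ for almost every $u$. For such $u$, the functions $M_{F_n,u}$ tend to $M_{F,u}$ in $L^2(\mathrm d\lambda)$. By \eqref{eq:plancherel} they also converge in $L^2(\lambda^{Q/2-1}\di\lambda)$, necessarily to the same limit. Therefore
\[
k_{f(\sqrt\Delta)}(\cdot,u)=\cT\big(k_{f(\sqrt{\tilde\Delta})}(\cdot,u)\big)\qquad\text{for almost all }u .
\]
Now use \eqref{eq:H3}, and \eqref{eq:scaling} with $\rho=e^{-u/2}$.
\end{proof}

The identity takes a convenient form when $\hat f'$ is supported near two points $\pm n$.

\begin{lem}\label{lem:shell}
Let $n\ge1$ and let $\gamma$ be smooth and supported in $[1,8]$. There is a unique $f\in\cE_{n+3}$ with $g_f=e^{-n}\gamma(e^{-n}\cdot)$, and
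\[
\|k_{f(\sqrt\Delta)}\|_1=\int_\RR\big[\gamma(2e^{-n}\cosh u+|\cdot|^2)\big]\di u .
\]
Moreover $\|\hat f'\|_{H^\sigma}\sim\|\gamma\|_{H^\sigma}$ for each $\sigma\ge0$, uniformly in $n$.
\end{lem}
\begin{proof}
The condition on $g_f$ means that
\[
\hat f'(n+t)=-2\pi^2\,(e^t-e^{-2n-t})\,\gamma(e^t+e^{-2n-t}),\qquad t\ge-n .
\]
This determines an odd test function $\hat f'$, which has a unique compactly supported primitive, and that primitive is even. The right-hand side vanishes unless $-\log2\le t\le\log8$. On this interval $t\mapsto e^t+e^{-2n-t}$ has bounded derivatives of all orders, and its first derivative is at least $1/2-2e^{-2}>0$. This proves the equivalence of norms. The formula for the $L^1$-norm follows from \eqref{eq:identity}, and \eqref{eq:scaling} with $\rho=e^{n/2}$.
\end{proof}

\subsection{$L^1$-estimates}

The next result takes the place of \cite[Proposition 5.1]{MOV}.

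\begin{prop}\label{prp:L1L2}
Let $\sigma>\thr-1$. For all $r>0$ and $f\in\cE_r$,
\[
\|k_{f(\sqrt\Delta)}\|_1\lesssim r^{3/2}\Big(\int_0^\infty|f(\lambda)|^2\,\lambda^2\,(1+\min\{r,1\}\lambda)^{2\sigma}\di\lambda\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
\emph{Case $r\le2$.} Consider the following functions of $w\in\RR^3$:
\[
\Psi(w)=g_f(2+|w|^2),\qquad \kappa(w)=-\frac{\hat f'(|w|)}{4\pi^2|w|}.
\]
The Fourier transform of $\kappa$ is $f(|\xi|)$. Moreover $\Psi=(A\kappa)\circ\Theta$, where $A(w)=|w|/\sinh|w|$ and $\Theta$ is the diffeomorphism $w\mapsto2\operatorname{arcsinh}(|w|/2)\,w/|w|$. The functions $A(r\cdot)$, the maps $r^{-1}\Theta(r\cdot)$ and the inverses of these maps are bounded in $C^\infty$ on compact sets, uniformly in $r\le2$. Also $\Psi(r\cdot)$ is supported in the ball of radius $2$. Hence $\|\Psi(r\cdot)\|_{H^\sigma}\lesssim\|\kappa(r\cdot)\|_{H^\sigma}$.

Now $g_f(2\cosh u+|v|^2)=\Psi(v,2\sinh(u/2))$. Substitute $2\sinh(u/2)=rU$ in \eqref{eq:identity}. By \eqref{eq:scaling}, Lemma \ref{lem:plane}(i) and the Cauchy--Schwarz inequality,
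\[
\|k_{f(\sqrt\Delta)}\|_1\le r^3\int_{-2}^2[\Psi(r\cdot,rU)]\di U\lesssim r^3\|\Psi(r\cdot)\|_{H^\sigma(\RR^3)}\lesssim r^3\|\kappa(r\cdot)\|_{H^\sigma(\RR^3)} .
\]
By Plancherel's theorem on $\RR^3$, this is the required bound.

\emph{Case $r>2$.} Take a smooth even partition of unity $(\chi_n)_{n\ge0}$ such that $\chi_0$ is supported in $[-2,2]$ and $\chi_n(t)=\chi(|t|-n)$ for $n\ge1$, with $\chi$ supported in $[0,2]$. Then $f=\sum_{n\le r}f_n$, where $f_n\in\cE_{n+2}$ is defined by $\hat f_n'=\chi_n\hat f'$. We claim that
\[
\|k_{f_n(\sqrt\Delta)}\|_1\lesssim(n+1)\,\|\chi_n\hat f'\|_{H^\sigma}.
\]
For $n=0$ this is the first case. For $n\ge1$, the function $f_n$ has the form considered in Lemma \ref{lem:shell}. The integrand there vanishes for $|u|>n+3$, and it is $O(\|\gamma\|_{H^\sigma})$ by Lemma \ref{lem:plane}(ii). This proves the claim.

Since $\sum_n\|\chi_n\hat f'\|_{H^\sigma}^2\lesssim\|\hat f'\|_{H^\sigma}^2$, summation gives $\|k_{f(\sqrt\Delta)}\|_1\lesssim r^{3/2}\|\hat f'\|_{H^\sigma}$, as required.
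\end{proof}

\section{The multiplier theorem}\label{s:theorem}

The passage from Proposition \ref{prp:L1L2} to Theorem \ref{thm:main}(i) follows \cite[Section 5]{MOV}, and we borrow two facts from that paper. Let $R_x$ denote right translation by $x\in G$. First, by \cite[Proposition 4.2 and Lemma 5.4]{MOV},
\begin{equation}\label{eq:heat}
\|R_xh_t-R_{x'}h_t\|_1\lesssim t^{-1/2}\varrho(x,x')\qquad\forall t>0 .
\end{equation}
Second, let $F$ be bounded and real, and let $k_j$ be the kernel of $F(\Delta)\psi(2^{-j}\Delta)$. Suppose that, for some $\eps>0$ and uniformly in $j\in\ZZ$,
\begin{equation}\label{eq:CZ}
\|(1+2^{j/2}|\cdot|_\varrho)^\eps k_j\|_1\lesssim1,\qquad\|R_xk_j-R_{x'}k_j\|_1\lesssim2^{j/2}\varrho(x,x') .
\end{equation}
Then $F(\Delta)$ has all the boundedness properties listed in Theorem \ref{thm:main}(i); see \cite[Theorems 3.2, 3.8, 3.20 and the end of Section 5]{MOV}.

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)}]
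Pick $\sigma>\thr-1$ and $\eps>0$ with $s_0>3/2+\eps$ and $s_\infty>3/2+\sigma+\eps$. Let $H\in H^s$ be supported in $[1/4,4]$, and decompose it as in \eqref{eq:decomp}. The function $f_\ell(t^{1/2}\cdot)$ belongs to $\cE_r$ with $r=2^\ell t^{1/2}$. So finite propagation speed and Proposition \ref{prp:L1L2} give
\[
\|(1+t^{-1/2}|\cdot|_\varrho)^\eps k_{f_\ell(\sqrt{t\Delta})}\|_1\lesssim2^{\ell(\eps+3/2)}\,(1+\min\{2^\ell,t^{-1/2}\})^\sigma\,\|f_\ell\|_{(\sigma+1)} .
\]
Summing over $\ell$, we obtain
\begin{equation}\label{eq:compact}
\|(1+t^{-1/2}|\cdot|_\varrho)^\eps k_{H(t\Delta)}\|_1\lesssim\begin{cases}\|H\|_{H^{s_0}}&\text{if }t>1,\\ \|H\|_{H^{s_\infty}}&\text{if }t\le1.\end{cases}
\end{equation}
We may assume that $F$ is real. With $t=2^{-j}$ and $H=F(2^j\cdot)\psi$, \eqref{eq:compact} is the first condition in \eqref{eq:CZ}. Further $k_j=k_{\tilde H(t\Delta)}*h_t$, where $\tilde H(\lambda)=e^\lambda H(\lambda)$. So the second condition follows from Young's inequality, \eqref{eq:heat}, and \eqref{eq:compact} for $\tilde H$.
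\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(ii)}]
\emph{The condition at infinity.} For abelian $N$ the assertion follows by transplantation to $\RR^{Q+1}$, as noted in \cite[Section 1]{MOV}. Let $N$ be nonabelian, so that $\thr\ge3/2$. Suppose that the $L^p$ statement holds for all $p\in(1,\infty)$ with some $s_0$ and some $s_\infty<\thr+1/2$. Increasing these numbers, we may assume that both exceed $3/2$. By the closed graph theorem,
\[
\|F(\Delta)\|_{L^p\to L^p}\le C_p\,(\|F\|_{0,s_0}+\|F\|_{\infty,s_\infty}).
\]

Fix $\eps>0$, set $\sigma=s_\infty-3/2+\eps$, and choose $p$ with $(Q+1)/p'<\eps$. Let $f\in\cE_r$, $r\ge1$, and $F(\lambda)=(1+\lambda)^{\eps/2}f(\sqrt\lambda)$. Then
\[
k_{f(\sqrt\Delta)}=\frac1{\Gamma(\eps/2)}\int_0^\infty t^{\eps/2-1}e^{-t}\,F(\Delta)h_t\di t .
\]
We have $\|h_t\|_p\lesssim1+t^{-(Q+1)/(2p')}$, by the small-time estimates in \cite[Section 4.1]{MOV} and the contractivity of the heat semigroup. Together with \eqref{eq:band}, this gives $\|k_{f(\sqrt\Delta)}\|_p\lesssim r^M\|f\|_{(\sigma+1)}$ for some $M$. By Poincar\'e's inequality, $\|f\|_{(\sigma+1)}\lesssim r\|\hat f'\|_{H^\sigma}$. The support of the kernel has measure $O(e^{Qr})$ \cite[Proposition 2.8]{MOV}, so H\"older's inequality yields
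\[
\|k_{f(\sqrt\Delta)}\|_1\lesssim e^{\eps r}\|\hat f'\|_{H^\sigma}.
\]

Apply this to the function $f$ of Lemma \ref{lem:shell}, and restrict the integral there to $0\le u\le1$. We find some $c\in(0,4e^{-n})$ with $[\gamma(c+|\cdot|^2)]\lesssim e^{\eps n}\|\gamma\|_{H^\sigma}$. Since $Q-1>\thr-1$, Lemma \ref{lem:plane}(ii) applies with exponent $Q-1$ to $\gamma(c+\cdot)-\gamma$. Hence, for all $n\ge1$ and all smooth $\gamma$ supported in $[1,8]$,
\begin{equation}\label{eq:twoterms}
[\gamma(|\cdot|^2)]\lesssim e^{\eps n}\|\gamma\|_{H^\sigma}+e^{-n}\|\gamma\|_{H^Q}.
\end{equation}

Now let $F$ be any smooth function supported in $[1/4,4]$, and define $\Phi$ by $\hat\Phi=F(|\cdot|^2)$. Then $\|(1+|\cdot|)^s\partial^\alpha\Phi\|_2\lesssim\|F\|_{H^s}$ for each multi-index $\alpha$. Choose a smooth $\eta$ supported in $[1,8]$ with $\sum_{j\in\ZZ}\eta(4^{-j}\cdot)=1$ on $(0,\infty)$. Write $\Phi=\sum_{j\ge0}\Phi_j$, where $\Phi_j=\Phi\,\eta(4^{-j}|\cdot|^2)$ for $j\ge1$. Lemma \ref{lem:plane}(i) gives $[\Phi_0]\lesssim\|F\|_2$. For $j\ge1$ we have $4^j\Phi_j(2^jv)=\gamma_j(|v|^2)$, where $\gamma_j$ is supported in $[1,8]$ and $\|\gamma_j\|_{H^a}\lesssim2^{j(a+1-s)}\|F\|_{H^s}$ for each $a\ge0$. By \eqref{eq:scaling}, and \eqref{eq:twoterms} with $n=Qj$,
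\[
[\Phi_j]\lesssim2^{j(\sigma+1+2Q\eps-s)}\|F\|_{H^s}.
\]
Since $\|k_{F(L)}\|_1=[\Phi]$, the estimate \eqref{eq:L1} holds for all $s>\sigma+1+2Q\eps$. Letting $\eps\to0$, we get $\thr\le s_\infty-1/2$ from Lemma \ref{lem:threshold}, a contradiction.

\emph{The condition at zero.} Suppose that the $H^1(G)\to L^1(G)$ statement holds for some $(s_0,s_\infty)$; we may assume $s_0>1/2$. Take $\varphi\in\cE_r$ with $r$ small and with no zeros in $[1/8,1/4]$. The function $\Delta k_{\varphi(\sqrt\Delta)}$ is square integrable, has integral zero and is supported in a small ball. So one of its left translates is a multiple of an atom. Apply to it the multipliers supported in $[1/64,1/16]$, for which $\|\cdot\|_{\infty,s_\infty}$ vanishes. By the closed graph theorem,
\[
\|k_{f(\sqrt\Delta)}\|_1\lesssim\|f\|_{H^{s_0}}
\]
for all smooth even $f$ supported in $\{1/8\le|\lambda|\le1/4\}$.

On the other hand, $q\ge2$, and $\Phi$ is the push-forward of $\cT\Phi$ under the homomorphism $N\to\RR^2$ given by two coordinates of the first layer. So $[\Phi]\ge\|\Phi\|_{L^1(\RR^2)}$, and \eqref{eq:identity} gives
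\[
\|k_{f(\sqrt\Delta)}\|_1\ge\frac1\pi\int_0^\infty t\,|\hat f'(t)|\di t .
\]
By Proposition \ref{prp:L1L2} and a dyadic decomposition of $\hat f$, this extends to all even Schwartz functions. Take $f(\lambda)=e^{iR\lambda^2}\chi(\lambda)$, with a fixed nonzero even cutoff $\chi$ supported as above. Then $\|f\|_{H^{s_0}}\lesssim R^{s_0}$ and $\|\hat f'\|_2\sim1$, while $\|\hat f'\|_\infty\lesssim R^{-1/2}$ by van der Corput's lemma. It follows that $\int_{c_0R}^\infty|\hat f'|^2\gtrsim1$ for some $c_0>0$, whence $\int_0^\infty t|\hat f'(t)|\di t\gtrsim R^{3/2}$. Letting $R\to\infty$, we conclude that $s_0\ge3/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ch} M. Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991).

\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge University Press, 1990.

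\bibitem{CGHM} M. Cowling, S. Giulini, A. Hulanicki and G. Mauceri, \emph{Spectral multipliers for a distinguished Laplacian on certain groups of exponential growth}, Studia Math. 111 (1994).

\bibitem{Di} J. Dixmier, \emph{Enveloping algebras}, American Mathematical Society, 1996.

\bibitem{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).

\bibitem{HY} Z. Han and Z. Yang, \emph{A sharp spectral multiplier theorem on the Engel group}, arXiv:2610.08976.

\bibitem{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993).

\bibitem{HS} W. Hebisch and T. Steger, \emph{Multipliers and singular integrals on exponential growth groups}, Math. Z. 245 (2003).

\bibitem{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984).

\bibitem{Ma} A. Martini, \emph{Analysis of joint spectral multipliers on Lie groups of polynomial growth}, Ann. Inst. Fourier 62 (2012).

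\bibitem{Ma2} A. Martini, \emph{Spectral multipliers on Heisenberg--Reiter and related groups}, Ann. Mat. Pura Appl. 194 (2015).

\bibitem{MM1} A. Martini and D. M\"uller, \emph{Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups}, Proc. Lond. Math. Soc. 109 (2014).

\bibitem{MM2} A. Martini and D. M\"uller, \emph{Spectral multipliers on $2$-step groups: topological versus homogeneous dimension}, Geom. Funct. Anal. 26 (2016).

\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023).

\bibitem{MOV} A. Martini, A. Ottazzi and M. Vallarino, \emph{Spectral multipliers for sub-Laplacians on solvable extensions of stratified groups}, J. Anal. Math. 136 (2018); numbering as in arXiv:1504.03862.

\bibitem{MP} A. Martini and P. Plewa, \emph{A sharp multiplier theorem for solvable extensions of Heisenberg and related groups}, arXiv:2305.03467.

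\bibitem{MaMe} G. Mauceri and S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana 6 (1990).

\bibitem{MS} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994).

\bibitem{MT} D. M\"uller and C. Thiele, \emph{Wave equation and multiplier estimates on $ax+b$ groups}, Studia Math. 179 (2007).

\bibitem{NG} Y. Nouaz\'e and P. Gabriel, \emph{Id\'eaux premiers de l'alg\`ebre enveloppante d'une alg\`ebre de Lie nilpotente}, J. Algebra 6 (1967).

\end{thebibliography}

\end{document}
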